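\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Stwo}{\mathbb{S}^2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jm}{\langle m\rangle}
\newcommand{\Fstat}{F_{\mathrm{stat}}}
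\newcommand{\Step}[2]{\smallskip\noindent\textbf{Step #1: #2.}}

\title[Sharp energy bound for Maxwell on Kerr]{The sharp energy bound for the Maxwell field on a Kerr black hole exterior, up to and including extremality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Maxwell fields of finite energy outside a Kerr black hole with any rotation $|a|\le M$, without symmetry assumptions. For the $L^2$ energy on the hypersurfaces of constant $t$, we prove that the best constant in the estimate $E(t)\le CE(0)$ is $\min(1+|t|/M,\,M/\sqrt{M^2-a^2})$, up to a universal factor. Thus the uniform energy bound holds exactly when $|a|<M$, and its constant is the inverse of the surface gravity. The upper bound follows from an estimate that is uniform in $|a|\le M$, loses no derivatives, and puts the weight $r/(r-r_-)$ on the initial energy density. With the same weight, we prove a uniform Morawetz estimate with a logarithmic loss, and convergence to a Coulomb solution. Without the weight, this convergence fails when $|a|=M$.
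\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines, up to a universal constant, how much the energy of a Maxwell field can grow outside a Kerr black hole. Andersson and Blue \cite{AB} proved an energy bound and decay to a Coulomb solution when the rotation parameter $a$ and the mass $M$ satisfy $|a|\ll M$. We treat the whole range $|a|\le M$.

The exterior is $\Reals\times(r_+,\infty)\times\Stwo$, and its metric in Boyer-Lindquist coordinates is
\[
g=-\frac{\Delta}{\Sigma}(\di t-a\sin^2\theta\,\di\phi)^2+\frac{\Sigma}{\Delta}\di r^2+\Sigma\,\di\theta^2+\frac{\sin^2\theta}{\Sigma}\big((r^2+a^2)\di\phi-a\,\di t\big)^2,
\]
where
\[
r_\pm=M\pm\sqrt{M^2-a^2},\quad \Delta=(r-r_+)(r-r_-),\quad p=r-ia\cos\theta,\quad \Sigma=|p|^2 .
\]
A Maxwell field is a real two-form $F$ such that
\begin{equation}\label{eq:Maxwell}
\di F=0,\qquad \di{*F}=0 .
\end{equation}
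Let $\vec E$ and $\vec B$ be its electric and magnetic parts relative to the unit vector $\hat T=(\Sigma\Delta)^{-1/2}((r^2+a^2)\partial_t+a\partial_\phi)$, and put $|F|^2=|\vec E|^2+|\vec B|^2$. With $\Sigma_t$ denoting a level set of $t$ and $\di\Omega=\sin\theta\,\di\theta\,\di\phi$, define
\[
E[F](t)=\int_{\Sigma_t}|F|^2\,r^2\di r\,\di\Omega,\qquad
E_*[F]=\int_{\Sigma_0}\frac{r}{r-r_-}|F|^2\,r^2\di r\,\di\Omega .
\]
The first of these is the Maxwell energy of \cite{AB}.

\begin{theorem}[Sharp energy bound]\label{thm:energy}
There is a universal constant $C$ such that the following holds for all $M>0$, $|a|\le M$ and $t\in\Reals$. Every finite energy solution of \eqref{eq:Maxwell} satisfies
\begin{equation}\label{eq:main}
E[F](t)\le C\int_{\Sigma_0}\min\Big(\frac{r}{r-r_-},\,1+\frac{|t|}{M}\Big)|F|^2\,r^2\di r\,\di\Omega\le CE_*[F].
\end{equation}
Moreover, with the supremum taken over all nonzero finite energy solutions,
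\begin{equation}\label{eq:sharp}
\frac{G}{C}\le\sup_F\frac{E[F](t)}{E[F](0)}\le CG,\qquad
G=\min\Big(1+\frac{|t|}{M},\,\frac{M}{\sqrt{M^2-a^2}}\Big).
\end{equation}
\end{theorem}

Theorem 1.1 of \cite{AB} bounds the sum of $E[F]$ and an auxiliary Fackerell-Ipser energy, which contains first derivatives of $F$. That energy need not be finite in theorem \ref{thm:energy}, and we do not estimate it.

The stationary Coulomb solutions do not decay. Let $\Fstat$ be the one with the same electric and magnetic charges as $F$. Let $|F_{\mathrm{rad}}|^2$ be the part of $|F|^2$ due to the radial components of $\vec E$ and $\vec B$, and set
\[
\cM[F]=\int_\Reals\int_{\Sigma_t}\frac{M}{r^4}\Big(\Delta|F|^2+(r-r_-)^2|F_{\mathrm{rad}}|^2\Big)r^2\di r\,\di\Omega\,\di t .
\]
For fixed $|a|<M$, this is equivalent to the bulk term $B_\pm+B_0$ of \cite[theorem 1.3]{AB}. Its weight does not vanish at the orbiting null geodesics, so some loss of regularity is unavoidable.

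\begin{theorem}[Uniform Morawetz estimate]\label{thm:Morawetz}
There is a universal constant $C$ such that, for all $M>0$, $|a|\le M$, and nonzero solutions of \eqref{eq:Maxwell} with $E_*[F]$ and $E_*[\mathcal L_{\partial_t}F]$ finite,
\[
\cM[F-\Fstat]\le CE_*[F]\,\log\Big(2+\frac{M^2E_*[\mathcal L_{\partial_t}F]}{E_*[F]}\Big).
\]
\end{theorem}

\begin{corollary}[Asymptotics]\label{cor:asymptotics}
If $|a|\le M$ and $E_*[F]<\infty$, then the energy of $F-\Fstat$ in each compact subset of $(r_+,\infty)\times\Stwo$ tends to zero as $|t|\to\infty$. For $|a|<M$, this covers every finite energy solution.

If $|a|=M$, every finite energy solution has $E[F](t)=o(|t|)$. For each positive function $\varphi(t)=o(t)$, there is a finite energy solution whose energy in $\{2M\le r\le4M\}$ is not $O(\varphi(t))$ as $t\to\infty$.
\end{corollary}

Four difficulties have to be overcome.
\begin{enumerate}
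\item Superradiant amplification must be bounded uniformly as $|a|\to M$, including at the frequency of the horizon. We use Whiting's transform \cite{Whiting}. The transformed equation depends regularly on the parameters even there, and both amplitudes at infinity can be read off at its two finite singular points.
\item Near extremality, the exterior has a throat \cite{BH} whose length is of order $\log(M/(r_+-r_-))$. No Killing field is time-like along all of it, and waves can cross it arbitrarily slowly. For such waves, we estimate the flux of the Fackerell-Ipser energy by half a radial derivative of each factor. This norm is insensitive to the speed.
\item Adding up estimates along the throat loses a logarithm. Conservation of angular momentum removes the loss, because the waves that carry angular momentum of the wrong sign are confined behind a potential barrier.
\item The conserved energies degenerate at zero frequency and at the frequency of the horizon. This affects data near infinity and near the bifurcation sphere. We first evolve such data in model space-times without trapping or superradiance.
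\end{enumerate}

\subsection{Previous results}

For $a=0$, decay of Maxwell fields was proved in \cite{Blue,ST,ABB,Pasqualotto}. For $|a|\ll M$, the result of \cite{AB} was followed by Ma's estimates for the extreme components \cite{Ma}. For $|a|<M$, the scalar wave equation was treated by Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR}, and recently in physical space by He and Klainerman \cite{HK}. The Teukolsky equation in this range was treated by Shlapentokh-Rothman and Teixeira da Costa \cite{SRTdC} and by Millet \cite{Millet}.

The closest earlier work is that of Benomio and Teixeira da Costa \cite{BTdC}. For each $|a|<M$, they prove decay, and boundedness without loss of derivatives, for the full Maxwell field. Their proof rests on the estimates of \cite{SRTdC}, whose norms contain derivatives of $F$ and whose constants depend on $a$. For $|a|=M$, their result concerns a fixed azimuthal mode and is conditional on a conjecture for the Teukolsky equation. Other results for extremal rotating black holes include decay of axisymmetric scalar waves \cite{Aretakis}, mode stability away from the frequency of the horizon \cite{TdC}, azimuthal instabilities \cite{Gajic}, and decay of scalar waves on strongly charged Kerr-Newman space-times \cite{FGW}.

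Several of our tools are borrowed. The separation of variables is due to Teukolsky \cite{Teukolsky}, and we use it in Chandrasekhar's form \cite{Chandra}. Whiting's transform was extended to real frequencies in \cite{SR,AMPW,TdC}. Splitting a solution according to where it is trapped, and using a different time-like vector field for each piece, comes from \cite{DRSR}. Our duality arguments are of the kind introduced by Kato \cite{Kato}. The lower bound uses Gaussian beams as in \cite{Ralston,Sbierski}. From \cite{Millet,SRTdC} we take one qualitative fact, theorem \ref{thm:known}, which justifies the Fourier transform in time. All uniform estimates are proved here.

\subsection{Outline of the proof and the core estimates}

Let $M=1$ and $0<a<1$, and fix an azimuthal number $m$. A solution with smooth, compactly supported data is a superposition of modes, labelled by $k=(\omega,\ell)$. A mode is determined by the pair $c$ of its incoming amplitudes. Let $A_H$ and $A_\infty$ be the sums of its squared amplitudes at the horizon and at infinity. Put
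\[
\rho=r-r_-,\qquad \omega_+=\omega-\frac{am}{2r_+},\qquad \jm=1+|m|,\qquad w_\rho=|\omega_+|+\rho\jm .
\]
The core estimates are
\begin{align}
A_H+A_\infty&\lesssim|c|^2,\tag{I}\label{I}\\
E_I(t)&\lesssim\int w_\rho|c|^2\,\di k,\tag{II}\label{II}\\
E(t)&\lesssim\int w_1|c|^2\,\di k,\tag{III}\label{III}\\
\int w_1|c|^2\,\di k&\lesssim E_* .\tag{IV}\label{IV}
\end{align}
In \eqref{II}, $E_I$ is the energy in a dyadic shell $I$ of the region $r_+-r_-\lesssim r-r_+\lesssim1$. In \eqref{IV}, the data are supported in that region. For such data, \eqref{III} and \eqref{IV} give $E(t)\lesssim E_*$. The remaining data are reduced to a source in a single shell. Since the constants are uniform, the cases $a=0$ and $a=1$ follow by continuity.

Section \ref{s:geometry} fixes notation and constructs cut-offs that respect the constraints. Section \ref{s:modes} reduces the Maxwell equation to a real first order radial system. Section \ref{s:ode} estimates its solutions and proves \eqref{I}. Section \ref{s:packets} proves \eqref{II} and \eqref{III}. Section \ref{s:Cauchy} proves \eqref{IV} and treats general data. The theorems are deduced in section \ref{s:proofs}.

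\section{Notation and the geometry of the exterior}\label{s:geometry}

\subsection{Radial variables}

By scaling and reflection, we take $M=1$ and $0\le a\le1$. Let
\[
b=\sqrt{1-a^2},\qquad x=r-r_+,\qquad z=r-1,\qquad s=\log x,
\]
so that $\rho=x+2b$ and $\Delta=x\rho=z^2-b^2$. Let $\di r_*=(r^2+a^2)\Delta^{-1}\di r$. For $b>0$, define $y>0$ by $z=b\cosh y$, so that $\di y=\Delta^{-1/2}\di r$. On a function of $r$, a prime denotes $\partial_r$. For $N\ge1$, let
\[
\cR_N=\{b/N\le x\le N\}.
\]
The constants in $\lesssim$ and $\sim$ are independent of $a$, the time, the frequencies and the solution. In statements about $\cR_N$, they may depend on $N$. Such statements hold for every $N$, so we freely enlarge $N$ by fixed factors. On $\cR_N$, one has $x\sim z\sim\rho\sim\sqrt\Delta$ and $\di y\sim\di s$.

\subsection{Energies and fluxes}

In terms of the Kinnersley tetrad
\[
l=\frac{(r^2+a^2)\partial_t+a\partial_\phi}{\Delta}+\partial_r,\quad
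\underline l=\frac{\Delta}{2\Sigma}(l-2\partial_r),\quad
\mathbf m=\frac{ia\sin\theta\,\partial_t+\partial_\theta+i\csc\theta\,\partial_\phi}{\sqrt2\,\bar p},
\]
define
\[
\psi_+=\Delta F(l,\mathbf m),\qquad
\Upsilon=\frac{p}{\sqrt2}\big(F(l,\underline l)+F(\bar{\mathbf m},\mathbf m)\big),\qquad
\psi_-=2p^2F(\bar{\mathbf m},\underline l).
\]
These have spin weights $1$, $0$ and $-1$. Then $E\sim\int e\,\di r$, where
\[
e=\int_{\Stwo}\Sigma|F|^2\di\Omega=e_\pm+e_0,\quad
e_\pm=\int_{\Stwo}\frac{|\psi_+|^2+|\psi_-|^2}{\Delta}\di\Omega,\quad
e_0=2\int_{\Stwo}|\Upsilon|^2\di\Omega .
\]
We also write $n=\Delta e$.

Choose the orientation so that $\psi_\pm$ and $\Upsilon$ are complex linear in $\cF=F+i{*F}$. The Maxwell equation is $\di\cF=0$. We write $\cF(t)$ for the pull-back of $\cF$ to $\Sigma_t$. The normal to $\Sigma_t$ has speed $a\sin\theta\sqrt\Delta/(r^2+a^2)\le1/2$ relative to $\hat T$, so $\cF(t)$ determines $\cF$ along $\Sigma_t$ and has comparable length. Initial data are closed complex two-forms on $\Sigma_0$. We call data, and the corresponding solution, \emph{regular} if the data are smooth and compactly supported. A solution has \emph{azimuthal number} $m$ if $\mathcal L_{\partial_\phi}\cF=im\cF$. Different azimuthal numbers are orthogonal in $e_\pm$ and $e_0$.

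The polarised energy current of a vector field $\xi$ is a constant multiple of
\begin{equation}\label{eq:current}
\iota_\xi\cF\wedge\overline{\cF'}=-\cF\wedge\iota_\xi\overline{\cF'} .
\end{equation}
Let $E_\xi(\cF,\cF')$ be its integral over $\Sigma_t$ and $f_\xi(\cF,\cF')$ its outward flux per unit time through a sphere. We omit the arguments when $\cF'=\cF$. If $\xi$ is Killing and $\chi=\chi(r)$, then
\begin{equation}\label{eq:identity}
\frac{\di}{\di t}E_{\chi\xi}=\int\chi'f_\xi\,\di r .
\end{equation}
Call $\xi$ \emph{bounded} if its components in an orthonormal frame containing $\hat T$ are $O(\sqrt\Delta/r)$. In this case, the density of $E_\xi$ is $O(e)$ and $f_\xi=O(n/r^2)$. Call $\xi$ \emph{uniformly time-like} if it is also future-directed with $-g(\xi,\xi)\gtrsim\Delta/r^2$. In this case, the density of $E_\xi$ is comparable to $e$. Let
\[
T_P=\partial_t+\frac{a}{r^2+a^2}\partial_\phi,\qquad T_H=\partial_t+\frac{a}{2r_+}\partial_\phi .
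\]
The field $T_P$ is parallel to $\hat T$ and uniformly time-like everywhere. The Killing field $T_H$ is bounded for $r\lesssim1$ and uniformly time-like where $x/b$ is small. The Killing field obtained by freezing the coefficient of $T_P$ at a point of $\cR_N$ is uniformly time-like on an $s$-interval of fixed length about that point. The usual components of the energy-momentum tensor give
\begin{gather}
(r^2+a^2)f_{\partial_t}+af_{\partial_\phi}=\frac12\int_{\Stwo}\big(|\psi_-|^2-|\psi_+|^2\big)\di\Omega,\label{eq:Poynting}\\
\Big|\frac{\di}{\di t}E_{T_P}\Big|\lesssim\int r^{-3}|f_{\partial_\phi}|\,\di r\lesssim\int r^{-3}\sqrt\Delta\,e\,\di r.\label{eq:Gronwall}
\end{gather}
In particular, the evolution is continuous on the space of finite energy data.

\subsection{Charge and cut-offs}\label{ss:cutoffs}

The complex charge is the integral of $\cF$ over any sphere of constant $(t,r)$. The Coulomb solutions are those with $\psi_\pm=0$ and $p\Upsilon$ constant, and there is exactly one for each charge \cite[section 3]{AB}. The Cauchy-Schwarz inequality on a sphere bounds the squared charge by $Cr^2e$. Hence, for every $t$ and $r$,
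\begin{equation}\label{eq:Coulomb}
e[\Fstat](r)\lesssim e[F](t,r).
\end{equation}
It is therefore enough to prove our upper bounds for charge-free solutions.

A \emph{shell} is an interval $I\subset\cR_N$ whose length in $s$ lies between two fixed positive constants, or the set $I\times\Stwo$. On a shell, $\rho$ is constant up to a bounded factor, and the induced metric is uniformly equivalent to the product of $\di s^2$ and the round metric. If $\|\cdot\|_I$ is the $L^2$ norm for this product, then
\begin{equation}\label{eq:shell}
E_I:=\int_Ie\,\di r\sim\rho^{-1}\int_In\,\di s\sim\rho\,\|\cF(t)\|_I^2 .
\end{equation}

For a closed, charge-free two-form $\cB$ on a shell, let $\cP\cB$ be the solution of $\di\fa=\cB$ with the least norm. One solution is found by solving on a sphere where $\cB$ has at most average size and integrating in $s$. Thus $\|\cP\cB\|_I\lesssim\|\cB\|_I$. The minimiser is co-closed, so elliptic regularity gives the same bound for its $H^1$ norm on a smaller shell, and gives interior smoothness when $\cB$ is smooth. The map $\cP$ is linear and commutes with rotations.

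If $\chi(s)$ changes between $0$ and $1$ in the interior of $I$, then
\begin{equation}\label{eq:cutoff}
\cC\cB=\chi\cB+\di\chi\wedge\cP\cB
\end{equation}
is closed and charge-free, and $\|\cC\cB\|_I\lesssim\|\cB\|_I$. Taking differences of such cut-offs, we can split regular data into regular pieces supported in shells with bounded overlap, and two pieces supported near the ends of $\Sigma_0$. This preserves the azimuthal number, and the values of $E_*$ for the pieces add up to at most $CE_*$.

\begin{lemma}[Density]\label{lem:density}
Regular data are dense among charge-free data, for each of the norms $E^{1/2}$ and $E_*^{1/2}$.
\end{lemma}
\begin{proof}
By mollification, it suffices to approximate by compactly supported data. At large $r$, the induced metric is uniformly equivalent to $r^2$ times the product metric. Hence the error from applying \eqref{eq:cutoff} on a distant dyadic interval is bounded by the tail of the norm. The same argument works as $r\to r_+$ if $a=1$. If $a<1$, both squared norms are equivalent near $r_+$ to $\int(|\iota_{\partial_s}\cB|^2+x|\cB_{\Stwo}|^2)\di s\,\di\Omega$, where $\cB_{\Stwo}$ is the part tangent to the spheres. The potential $\fa$ obtained by integrating in $s$ then has $\|\fa(s)\|^2_{L^2(\Stwo)}=o(|s|)$ as $s\to-\infty$. So $\di(\chi(\epsilon s)\fa)\to\cB$ near $r_+$ as $\epsilon\to0$, if $\chi$ has compact support and equals $1$ near $0$.
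\end{proof}

\section{Separated solutions of the Maxwell equation}\label{s:modes}

In sections \ref{s:modes}--\ref{s:Cauchy}, we assume that $0<a<1$ and that all solutions have azimuthal number $m$.

\subsection{Separation of variables}

For a field proportional to $e^{-i\omega t+im\phi}$, let
\begin{gather*}
K=(r^2+a^2)\omega-am,\qquad D,\,D^\dagger=\partial_r\mp iK/\Delta,\\
L_j,\,L_j^\dagger=\partial_\theta+j\cot\theta\pm(m\csc\theta-a\omega\sin\theta).
\end{gather*}
Equations \eqref{eq:NP}--\eqref{eq:middle1} below are classical; see \cite[chapter 8]{Chandra}. The Maxwell equation is
\begin{equation}\label{eq:NP}
\begin{aligned}
\Delta D(p\Upsilon)&=p^2L_1(\psi_+/p),&L_0(p\Upsilon)&=p^2D(\psi_-/p),\\
\Delta D^\dagger(p\Upsilon)&=-p^2L_1^\dagger(\psi_-/p),&L_0^\dagger(p\Upsilon)&=-p^2D^\dagger(\psi_+/p).
\end{aligned}
\end{equation}
For general time dependence, it holds with $\omega=i\partial_t$.

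For real $\omega$, the operator $L_1^*L_1+2a\omega\cos\theta$, where $L_1^*=-L_0^\dagger$, has an orthonormal basis of eigenfunctions $S_+$, indexed by $\ell\ge\ell_0=\max(1,|m|)$. Its eigenvalues $\lambda$ are simple, so $\lambda$ and $S_+$ are smooth in $a\omega$. One has
\[
L_0L_1S_+=BS_-,\qquad B=\sqrt{\lambda^2+4a\omega(m-a\omega)},
\]
where $S_-(\theta)$ equals $S_+(\pi-\theta)$ up to a sign.

The constant $B$ does not vanish (compare \cite{CTdC}). Indeed, the solutions of $L_0u=0$ are the multiples of $u_0=\tan^{-m}(\theta/2)e^{-a\omega\cos\theta}$, and those of $L_1u=0$ are the multiples of $u_0/\sin\theta$, which is singular. So $B=0$ would make $L_1S_+$ a nonzero multiple of $u_0$. Regularity then forces $m=0$. It follows that $\partial_\theta(\sin\theta\,S_+/u_0)$ is a nonzero multiple of $\sin\theta$, although its integral vanishes.

In the expansion $\psi_\pm=\sum_\ell P_\pm(r)S_\pm$ of a solution of \eqref{eq:NP}, each pair $(P_+,P_-)$ satisfies the Teukolsky equations and the Teukolsky-Starobinsky identities
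\begin{equation}\label{eq:Teukolsky}
\begin{aligned}
\Delta D^\dagger DP_-&=(\lambda+2i\omega r)P_-,&\Delta DDP_-&=BP_+,\\
\Delta DD^\dagger P_+&=(\lambda-2i\omega r)P_+,&\Delta D^\dagger D^\dagger P_+&=BP_- .
\end{aligned}
\end{equation}
These have a two-dimensional space of solutions. Conversely, each solution gives a Maxwell field with $\psi_\pm=P_\pm S_\pm$ and
\begin{equation}\label{eq:middle1}
\Upsilon=\frac{DP_-}{B}\Big(L_1S_+-\frac{ia\sin\theta}{p}S_+\Big)-\frac{P_-}{B}\,\frac{L_1S_+}{p}.
\end{equation}
We call this field a \emph{mode} of frequency $k=(\omega,\ell)$. The left column of \eqref{eq:NP} gives a second formula,
\begin{equation}\label{eq:middle2}
-2iK\Upsilon=pL_1(\psi_+/p)+pL_1^\dagger(\psi_-/p).
\end{equation}
Put $\Lambda=1+|\lambda|+|\omega|$. By the eigenvalue equation, for any coefficients $u_\ell$,
\begin{equation}\label{eq:orth}
\Big\|L_1\sum_\ell u_\ell S_+\Big\|^2\le\sum_\ell(\lambda+2|\omega|)|u_\ell|^2\le2\sum_\ell\Lambda|u_\ell|^2,
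\end{equation}
and the same holds for $L_1^\dagger$ and $S_-$.

From now on, $\omega\ne0$ and $\omega_+\ne0$. The frequency is \emph{superradiant} if $\omega\omega_+<0$.

\subsection{The frequency parameters}

Let
\begin{gather*}
\lambda_1=\frac{\lambda+B}{2},\qquad\lambda_2=\frac{\lambda-B}{2},\qquad W=\frac{K}{\sqrt\Delta},\qquad\Xi=W^2-\lambda_1,\\
\hat K=2\omega-am,\qquad K_+=K(r_+)=2r_+\omega_+=\hat K+2b\omega,\qquad\tilde w=|\omega_+|+\rho|\omega| .
\end{gather*}
Then $\lambda_1\lambda_2=\omega K(0)$ and $K=\omega\Delta+2\omega z+\hat K$. For $r\lesssim1$,
\begin{equation}\label{eq:weights}
|K|+\rho|\omega|\sim\tilde w\lesssim w_\rho\sim|\hat K|+\rho\jm .
\end{equation}

\begin{lemma}[Size of the parameters]\label{lem:parameters}
The following hold at every $r>r_+$.
\begin{enumerate}
\item $|m|\le a|\omega|+\sqrt{2\Lambda}$, \ $|\omega|r\le|W|+\sqrt{2\Lambda}$, and $B+|\lambda_1|+|\lambda_2|\lesssim\Lambda$.
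\item $W^2\ge2\lambda_2$.
\item $\Lambda\lesssim\max(W^2,\lambda_1)$.
\item If $W^2\le2\lambda_1$, then $\lambda_1\sim B\sim\Lambda$ and $|m|+|\omega|r\lesssim\sqrt{\lambda_1}$. If in addition $r$ is sufficiently large, then $\lambda_1\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $L_1=\mathring L-a\omega\sin\theta$. The eigenvalues of $\mathring L^*\mathring L$ are $\ell(\ell+1)$, so \eqref{eq:orth} gives the bound for $m$, and also $\lambda\ge-2|\omega|$. The rest of (1) follows from $|\omega|r^2\le|K|+a|m|-a^2|\omega|$ and the formula for $B$. The angular operator equals $\mathring L^*\mathring L-2am\omega+2a\omega\cos\theta+a^2\omega^2\sin^2\theta$. Hence
\begin{equation}\label{eq:lambda}
\lambda\ge(\ell_0+1)(\ell_0-2a|\omega|),
\end{equation}
with strict inequality when $a\omega\ne0$.

For (2), suppose that $\lambda_2>0$. The two terms in $K=\omega r^2+K(0)$ then have the same sign, so $W^2\ge4\lambda_1\lambda_2$. This suffices if $\lambda_1\ge1/2$. Otherwise $\lambda<1$, so $|\omega|>1/4$ by \eqref{eq:lambda}, and $W^2\ge\omega^2r^4/z^2\ge16\omega^2>1>2\lambda_2$.

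For (3), suppose that $W^2\le\epsilon\Lambda$ with $\epsilon$ small. By (1), $\omega^2+m^2\lesssim\Lambda$. If $\Lambda$ exceeds a fixed constant, it follows that $\lambda\ge\Lambda/2$. If not, $m$ takes finitely many values, and $|\omega|(r^2+a^2)\le a|m|+r|W|$ gives $2a|\omega|\le|m|+|W|$. By \eqref{eq:lambda}, the lowest eigenvalue is positive for $2a|\omega|\le\ell_0$. By continuity, $\lambda\gtrsim1$ if $\epsilon$ is small. In both cases, $\lambda_1\ge\lambda/2\gtrsim\Lambda$.

In (4), the bounds for $\lambda_1$, $m$ and $\omega$ follow from (1) and (3). They give $B^2=\lambda^2+O(\Lambda)$, so $B\sim\Lambda$ for large $\Lambda$. For bounded $\Lambda$, there are finitely many $(m,\ell)$, and $B$ is a positive continuous function of $a\omega$. Finally, if $\lambda_1<1$, then $m$ is bounded and $\omega=O(1/r)$. So \eqref{eq:lambda} gives $\lambda_1\ge2-O(1/r)$, which bounds $r$.
\end{proof}

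Define
\[
\gamma=\frac{|\hat K|}{\rho}+|\omega|\Big(\rho+\frac{b^2}{\rho^2}\Big),\qquad
\nu=\frac{\gamma}{\gamma+|\omega|},\qquad
\cT=\{r:|\Xi|\le\lambda_1/2\},
\]
\[
\vartheta_H=\min\Big(1,\frac{|\omega_+|}{b|\omega|}\Big),\qquad
\vartheta_\infty=\min\Big(1,\frac{|\omega|}{|\omega_+|}\Big).
\]
The set $\cT$ contains the turning points, and $\nu$ measures the relative slope of $W$. On $\cR_N$, one has $|W|\lesssim\gamma+|\omega|$ and $\nu\gtrsim\rho$.

\begin{lemma}[Shape of the potential]\label{lem:shape}
The function $W^2$ tends to infinity at both ends. It decreases up to a point $r_c$ and then increases. If $k$ is superradiant, $r_c$ is the only zero of $K$ in the exterior; otherwise $K$ has no such zero. Write $s_c=s(r_c)$.
\begin{enumerate}
\item If $r\le r_c$ and $r\lesssim1$, then $|K|\lesssim\vartheta_H\tilde w$. If also $r\in\cR_N$, then $\vartheta_H\gtrsim1$.
\item If $r\ge r_c$, then $|W|\le2|\omega|r$. If also $r\lesssim1$, then $\vartheta_\infty\gtrsim1$.
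\item On $\cR_N$, $\gamma\min(1,|s-s_c|)\lesssim|\partial_sW|\lesssim\gamma$.
\item There is a universal $N_0$ such that $|\partial_s\log|W||\ge1/4$ on $\cT\setminus\cR_{N_0}$. In particular, a component of $\cT$ that meets $\cR_N$ lies in $\cR_{CN}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the symmetry $(\omega,m)\mapsto(-\omega,-m)$, take $\omega>0$. One computes
\[
W'=\frac{2\omega r\Delta-zK}{\Delta^{3/2}}=\frac{zu}{\Delta^{3/2}},\qquad
u=\omega\Big(\Delta-\frac{2b^2}{z}\Big)-\hat K=\omega\Big(\Delta+\frac{2bx}{z}\Big)-K_+ .
\]
The function $u$ increases from $-K_+$ to infinity, which gives the first assertions.

For $r\le r_c$, one has $u\le0$ or $K\le0$. In either case, $\omega x\lesssim|K_+|\rho/b$, which gives (1). For $r\ge r_c$, one has $0\le zK\le2\omega r\Delta$, which gives (2). On $\cR_N$, $|\partial_sW|\sim|u|/\rho$ and $\partial_su\sim\omega(\rho^2+b^2/\rho)\gtrsim|u+\hat K|$. Thus $|u|\gtrsim\min(1,|s-s_c|)\,\partial_su$, and (3) follows.

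For (4), use $\partial_s\log|W|=2\omega rx/K-z/\rho$, where $z/\rho\in[1/2,1]$. On $\cT$, lemma \ref{lem:parameters}(4) shows that the first term is $O(\sqrt{x/\rho})$, and that it is $2+O(1/r)$ for large $r$.
\end{proof}

\subsection{The radial system}

Subtracting the equations in each row of \eqref{eq:Teukolsky} gives
\begin{equation}\label{eq:first}
2iKDP_-=(\lambda+2i\omega r)P_--BP_+,\quad
-2iKD^\dagger P_+=(\lambda-2i\omega r)P_+-BP_- .
\end{equation}
Since $1/K$ is integrable near both ends, there are amplitudes $\alpha_\pm$ and $\beta_\pm$ with
\begin{equation}\label{eq:amplitudes}
|K|^{-1/2}P_\pm=\begin{cases}\alpha_\pm e^{\mp i\omega r_*}+o(1),&r\to\infty,\\ \beta_\pm e^{\mp i\omega_+r_*}+o(1),&r\to r_+.\end{cases}
\end{equation}
Either pair determines the mode, and the asymptotics are locally uniform in $k$. Put
\begin{gather*}
c=(\alpha_+,\beta_-),\qquad A_\infty=|\alpha_+|^2+|\alpha_-|^2,\qquad A_H=|\beta_+|^2+|\beta_-|^2,\\
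A=\vartheta_HA_H+\vartheta_\infty A_\infty .
\end{gather*}

We use two forms of \eqref{eq:first} with real coefficients. For the first, write $P_\mp=U\pm iV$ and $(X,Y)=|K|^{-1/2}(U,V)$. Where $K\ne0$,
\begin{equation}\label{eq:XY}
\partial_\sigma Y=X,\qquad\partial_\sigma X=-qY,\qquad q=\frac{\Xi}{\Xi+B},\qquad\di\sigma=\frac{\Xi+B}{K}\di r .
\end{equation}
Here $\Xi+B=W^2-\lambda_2>0$, and $q$ is an increasing function of $W^2$. The quantity $H=|X|^2+q|Y|^2$ satisfies $H'=q'|Y|^2$. Hence
\begin{equation}\label{eq:H}
H\le A_H\quad\text{for }r<r_c,\qquad H\le A_\infty\quad\text{for }r>r_c .
\end{equation}

The second form is used only if $W^2<2\lambda_1$ somewhere. Let $\mu=\omega/\lambda_1$ and $Z=(V+\mu rU)/K$. Using $\lambda_2=\mu K(0)$, one finds
\begin{gather}
U'=-\Xi Z+\tau U,\qquad Z'=\frac{1+\mu^2r^2}{\Delta}U-\tau Z,\qquad\tau=\frac{\mu rK}{\Delta},\label{eq:UZ}\\
P_-=(1-i\mu r)U+iKZ,\qquad DP_-=(\lambda_1+i\omega r)Z-i\mu U.\label{eq:PZ}
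\end{gather}
This system is regular at $K=0$. Up to normalisation, $Z$ is the radial function in Lunin's separation of the vector potential \cite{Lunin,Dolan}. Where $W^2\lesssim\lambda_1$, lemma \ref{lem:parameters} gives $|\mu|r\lesssim1$ and $|\tau|\lesssim\Delta^{-1/2}$.

Both systems are trace-free, so
\begin{equation}\label{eq:J}
\cJ=\frac{|P_-|^2-|P_+|^2}{K}=\sgn\omega\,(|\alpha_-|^2-|\alpha_+|^2)=\sgn\omega_+\,(|\beta_-|^2-|\beta_+|^2)
\end{equation}
is constant. It equals $-4\Im(\bar UZ)$ when $Z$ is defined.

Finally, set
\[
n_k=\begin{cases}|P_+|^2+|P_-|^2,&W^2\ge2\lambda_1,\\ |U|^2+\lambda_1\Delta|Z|^2,&W^2<2\lambda_1.\end{cases}
\]
For a finite sum of modes $\cG_k$ with the same $\omega$ and distinct $\ell$,
\begin{equation}\label{eq:nk}
n\Big[\sum_\ell\cG_k\Big]\lesssim\sum_\ell n_k .
\end{equation}
To see this, split the sum at each $r$ according to the two cases, and apply \eqref{eq:orth}. In the first case, use \eqref{eq:middle2} and $W^2\gtrsim\Lambda$. In the second, use \eqref{eq:middle1}, \eqref{eq:PZ} and $B\sim\lambda_1\sim\Lambda$.

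\section{Estimates for a single mode}\label{s:ode}

This section bounds $n_k$ in terms of the amplitudes and proves core estimate \eqref{I}. By complex conjugation of \eqref{eq:first}, we may take $\omega>0$ in the proofs.

\subsection{The potential barrier}

If the set $\{\Xi<0\}$ is not empty, it is an interval $(r_1,r_2)$ containing $r_c$. Let $Q=\Re(\bar UZ)$. On this interval, \eqref{eq:UZ} gives
\begin{equation}\label{eq:Q}
Q'\ge\frac{|U|^2}{\Delta}+|\Xi||Z|^2\ge2\sqrt{\frac{|\Xi|}{\Delta}}\,|UZ|,\qquad
(|U|^2)'=2|\Xi|Q+2\tau|U|^2 .
\end{equation}
Where also $K>0$,
\begin{equation}\label{eq:X}
(|X|^2)'=2|\Xi|K^{-1}\big(Q-\mu r|X|^2\big).
\end{equation}
By \eqref{eq:H}, $|U|^2\le A_H|K|$ at $r_1$ and $|U|^2\le A_\infty K$ at $r_2$. The integral of $|\tau|$ over a subinterval of bounded length in $y$ is bounded.

\begin{lemma}[A barrier that extends far out]\label{lem:far}
For each sufficiently large $R_0$, there is an $R_1$ such that, if $r_2\ge R_1$, then $W^2\le\frac49\lambda_1$ on $[R_0,r_2/2]$, and
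\[
Q(r_2/4)\le CA_\infty,\qquad Q(R_0)\le CR_0\,\omega A_\infty .
\]
\end{lemma}
\begin{proof}
By lemma \ref{lem:parameters}(4), $\lambda_1\ge1$ and $W=\omega r+O(\sqrt{\lambda_1}/r)$ on $[R_0,r_2]$. Since $W(r_2)=\sqrt{\lambda_1}$, this gives the bound on $W$. As $Q$ is increasing, we may assume that $Q(r_2/4)>0$. The second equation in \eqref{eq:Q} then gives
\[
\lambda_1r_2\,Q(r_2/4)\lesssim|U(r_2)|^2\lesssim A_\infty\omega r_2^2 .
\]
This proves the first bound, since $\omega r_2\lesssim\sqrt{\lambda_1}$. The second follows because $Q'\ge|Q|/r$ on $[R_0,r_2/4]$, so that $Q/r$ is increasing there.
\end{proof}

Let $r_0=r_c$ if $k$ is superradiant, and $r_0=r_1$ otherwise. Define $r_3$ and $r_4$ by $y(r_3)=y(r_0)+\epsilon_0$ and $y(r_4)=y(r_0)+2\epsilon_0$. On $[r_c,r_2]$, one has $\partial_yW\le2\omega r\lesssim\sqrt{\lambda_1}$. We can therefore fix $\epsilon_0$ so that $W^2\le\lambda_1/4$ on $[r_c,r_4]$ in the superradiant case.

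\begin{lemma}[Bound for $U$]\label{lem:U}
On $\cR_N$, $|U|^2\lesssim A\tilde w$. If $k$ is superradiant and $r\ge r_4$, then $A$ can be replaced by $A_\infty+A_H/\lambda_1$.
\end{lemma}
\begin{proof}
Where $\Xi\ge0$, this follows from \eqref{eq:H} and lemma \ref{lem:shape}(1)--(2). So let $r\in(r_1,r_2)$.

\Step{1}{The case $Q(r)\le0$}
Here $Q\le0$ on $[r_1,r]$. Since $\tau\le0$ between $r_1$ and $r_0$, \eqref{eq:Q} and lemma \ref{lem:shape}(1) give
\[
|U|^2\lesssim|U(r_1)|^2\lesssim\vartheta_HA_H\,\tilde w(r_1)\qquad\text{on }[r_1,\min(r,r_4)].
\]
If $r\ge r_4$, then $|X|$ decreases on $[r_4,r]$ by \eqref{eq:X}. Moreover, $K(r_4)\ge2\omega(r_4-r_0)\gtrsim\omega\rho(r_4)$, so $K(r_4)\sim\tilde w(r_4)$. Thus
\[
|U(r)|^2\le\frac{K(r)}{K(r_4)}|U(r_4)|^2\lesssim\vartheta_HA_H\,\tilde w(r).
\]
In the superradiant case, integrate the second equation of \eqref{eq:Q} over $[r_c,r_3]$ and the first over $[r_3,r_4]$. With $\rho=\rho(r_4)$, this gives
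\[
|U(r_4)|^2\lesssim\rho\int_{r_3}^{r_4}\frac{|U|^2}{\Delta}\di r\le\rho\,|Q(r_3)|\lesssim\frac{|U(r_1)|^2}{\lambda_1},
\]
which is the stated gain.

\Step{2}{The case $Q(r)\ge0$}
Here $Q\ge0$ on $[r,r_2]$. We show that $|U(r)|^2\lesssim\vartheta_\infty A_\infty\tilde w$. Let $y(\bar r)=y(r)+1$. By \eqref{eq:Q}, $|U(r)|\lesssim|U|$ on $[r,\min(\bar r,r_2)]$. Consequently,
\begin{equation}\label{eq:UQ}
|U(r)|^2\lesssim\rho\,Q(\bar r)\qquad\text{if }\bar r\le r_2 .
\end{equation}
Fix $R_0$, depending on $N$, with $R_0\ge\bar r$. If $r_2\ge R_1$, then lemma \ref{lem:far} gives $Q(\bar r)\lesssim\omega A_\infty$. This suffices, because $\rho\omega\lesssim\vartheta_\infty\tilde w$.

Let $r_2\le R_1$, so that $\vartheta_\infty\gtrsim1$. If $|U|^2\le A_\infty K$ at $\min(\bar r,r_2)$, we are done. Otherwise $\bar r<r_2$, and there is a first point $\tilde r\in(\bar r,r_2]$ at which $|U|^2=A_\infty K$. If $K(\tilde r)=0$, then $Q(\tilde r)=0$. If $K(\tilde r)>0$, then $(|X|^2)'\le0$ at $\tilde r$, so \eqref{eq:X} gives $Q(\tilde r)\le\mu\tilde rA_\infty\lesssim\omega A_\infty$. Since $Q(\bar r)\le Q(\tilde r)$, estimate \eqref{eq:UQ} completes the proof.
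\end{proof}

\subsection{Pointwise and integrated bounds}

Suppose that $W^2<2\lambda_1$ somewhere. In the spirit of \cite{Fefferman}, define a local wavelength and a local speed by
\[
h(s)=\max\Big\{h\le1:h^2\sup_{|\tilde s-s|\le h}|\Xi(\tilde s)|\le1\Big\},\qquad v=\frac1{\sqrt{\lambda_1}\,h}.
\]
The function $h$ is $1$-Lipschitz, and $\lambda_1v^2\ge\max(1,|\Xi|)$. At a point of $\cR_N$ with $W^2<2\lambda_1$, \eqref{eq:weights} gives $\tilde w\lesssim\rho\sqrt{\lambda_1}$. So $W^2\lesssim\lambda_1$ within unit distance of this point, and $v\lesssim1$.

The function $\Delta\Xi$ is a polynomial of degree four in $r$. Hence, for $s$-intervals $J\subset\tilde J$ of comparable and bounded lengths, the equivalence of norms on such polynomials gives
\begin{equation}\label{eq:Markov}
\sup_{\tilde J}\big(|\Xi|+|J||\partial_s\Xi|\big)\lesssim\frac1{|J|}\int_J|\Xi|\,\di s .
\end{equation}

\begin{prop}[Pointwise bound]\label{prop:pointwise}
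On $\cR_N\setminus\cT$, one has $n_k\lesssim A\tilde w$. At points of $\cR_N$ with $W^2<2\lambda_1$,
\begin{equation}\label{eq:pointwise}
|U|^2\lesssim A\tilde w\,v,\qquad n_k\lesssim\frac{A\tilde w}{v}\,\mathsf L^2,\qquad
\mathsf L=\log\Big(2+\frac1{\sqrt{\lambda_1}\,\gamma}\Big).
\end{equation}
If $k$ is superradiant, then $A$ can be replaced by $A_\infty+A_H/\lambda_1$ where $\rho\ge C\rho(r_c)$.
\end{prop}
\begin{proof}
Where $W^2\ge2\lambda_1$, lemma \ref{lem:parameters} gives $q\sim1$, so $n_k\lesssim|K|H\lesssim A\tilde w$. In the rest of the proof, $W^2<2\lambda_1$ somewhere. Outside $\cT$, one has $v\gtrsim1$, so the bound for $U$ is lemma \ref{lem:U}. On a component of $\cT$ that meets $\cR_N$,
\[
|K|\sim\tilde w\sim\rho\sqrt{\lambda_1},\quad\Xi+B\sim\lambda_1,\quad\Big|\frac{\di\sigma}{\di s}\Big|\sim\sqrt{\lambda_1},\quad n_k\sim|K|(|X|^2+|Y|^2).
\]
Changing the signs of $\sigma$ and $X$ if necessary, we let $\sigma$ increase with $s$. The first two steps show that $|X|^2\lesssim Av$ on this component.

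\Step{1}{The part where $\Xi\ge0$}
This part consists of at most two intervals, on each of which $\Xi$ is monotone and equals $\lambda_1/2$ at the outer end. At that end, $H\lesssim A$. The two are treated alike, so consider one on which $\Xi$ decreases, and let $s_0$ be its right end. Put $d(s)=\min(1,s_0-s)$. Let $s_1$ be the first point with $d^2\Xi\le C_1$, where $C_1$ is a large constant.

For $s<s_1$, \eqref{eq:Markov} gives $|\partial_s\Xi|\lesssim\Xi/d$. Hence $\eta=\partial_\sigma q/(4q^{3/2})$ satisfies $|\eta|\lesssim C_1^{-1/2}$, and we may assume $|\eta|\le1/2$. Since $\eta^2$ is a rational function of $r$ of bounded degree, the total variation of $\eta$ on this interval is bounded. By \eqref{eq:XY},
\[
\partial_\sigma\Big(\frac H{\sqrt q}+2\eta\Re(\bar XY)\Big)=2(\partial_\sigma\eta)\Re(\bar XY),\qquad2|XY|\le\frac H{\sqrt q}.
\]
Gronwall's inequality gives $H\lesssim A\sqrt{\Xi/\lambda_1}\le Av$ for $s\le s_1$.

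For $s\in[s_1,s_0]$, one has $H(s)\le H(s_1)$, so it remains to check that $\Xi(s_1)\lesssim h(s)^{-2}$. If $h(s)\le d(s_1)$, this follows from the choice of $s_1$. Otherwise $|s-s_1|\le d(s_1)<h(s)$, and it follows from the definition of $h$.

\Step{2}{The part where $\Xi<0$}
At the ends of each interval of this part, the bound holds by step 1 or lemma \ref{lem:U}. The function $Q_1=\Re(\bar XY)$ satisfies $\partial_\sigma Q_1\ge|X|^2$ and $\partial_\sigma|X|^2=2|q|Q_1$. By symmetry, suppose that $Q_1(s)\le0$. Let $s_0$ be the left end and $h_0=h(s_0)$. Then $|X|$ decreases on $[s_0,s]$, which suffices if $h(s)\le4h_0$.

Otherwise $h_0<1$ and $s-s_0-h_0\ge h(s)/2$. By \eqref{eq:Markov}, the integral of $|q|\,\di\sigma$ over $[s_0,s_0+h_0]$ is at least a multiple of $v(s_0)$. Therefore $|Q_1(s_0+h_0)|\lesssim|X(s_0)|^2/v(s_0)\lesssim A$. Integrating $\partial_\sigma Q_1\ge|X|^2$ over $[s_0+h_0,s]$ now gives $\sqrt{\lambda_1}\,h(s)|X(s)|^2\lesssim A$.

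\Step{3}{Recovering $Z$}
Call $s$ \emph{flat} if $|\Xi|<\min(1,\lambda_1/2)$ on $[s-1,s+1]$. Let $s$ be a point with $W^2<2\lambda_1$ that is not flat, and let $J=[s-h/2,s+h/2]$, where $h=h(s)$. On $J$, we have shown that $|U|\lesssim U_0=(A\tilde wv(s))^{1/2}$.

By \eqref{eq:Markov}, $J$ has a subinterval on which $\Xi$ has one sign and $\int|\Xi|\,\di s\gtrsim1/h$. The factors $\exp(\pm\int\tau\,\di r)$, with the integral based at $s$, are bounded on $J$. By the second equation of \eqref{eq:UZ}, $Z\exp(\int\tau\,\di r)$ varies by $O(hU_0/\rho)$ on $J$. Integrating the equation for $U\exp(-\int\tau\,\di r)$ over the subinterval then gives $\rho|Z(s)|\lesssim hU_0$. Thus $n_k\lesssim A\tilde w/v$ at $s$. Flat points lie in $\cT$, so this also completes the proof of the first assertion.

\Step{4}{Flat points}
At a flat point, $v=\lambda_1^{-1/2}$, and \eqref{eq:Markov} and lemma \ref{lem:shape}(3) give $\sqrt{\lambda_1}\,\gamma\lesssim1$. Now $\gamma$ is a sum of nonnegative multiples of $\rho$, $\rho^{-1}$ and $\rho^{-2}$, so it grows exponentially in $s$ in at least one direction. Hence the interval of flat points ends within distance $C\mathsf L$. At its end, $|Y|^2\lesssim A/v$ by step 3. Along it, $|\partial_sY|^2\lesssim\lambda_1|X|^2\lesssim A/v$. This proves \eqref{eq:pointwise}.

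The argument used lemma \ref{lem:U} and \eqref{eq:H} only within unit distance of the given point, and on the components of $\cT$ that come that close. If $k$ is superradiant and $\rho\ge C\rho(r_c)$, these sets lie in $\{r\ge r_4\}$. This gives the last assertion.
\end{proof}

\begin{corollary}[Integrated bound]\label{cor:integrated}
For every shell $I$,
\[
\int_In_k\,\di s\lesssim A\tilde w\,\nu^{-3/4}\log(2+|\omega|).
\]
The logarithm can be omitted if the distance from $s_c$ to $I$ is bounded below. The last two factors can both be omitted if $I$ is disjoint from $\cT$ or from $\cR_{N_0}$.
\end{corollary}
\begin{proof}
Only $I\cap\cT$, which consists of at most two intervals, needs attention. There, $\sqrt{\lambda_1}\lesssim\gamma+|\omega|$. So $\mathsf L\lesssim\log(2/\nu)$ and $|\partial_s\Xi|\gtrsim\lambda_1\nu\min(1,|s-s_c|)$. Since $1/v\le\sqrt{\lambda_1/|\Xi|}$, each dyadic range of $|s-s_c|$ contributes $O(\nu^{-1/2})$ to $\int v^{-1}\di s$. Since $1/v\le\sqrt{\lambda_1}$, the range $|s-s_c|\le\lambda_1^{-1/2}$ contributes $O(1)$. If $s_c$ is within unit distance of $I\cap\cT$, then lemma \ref{lem:shape}(2) and \eqref{eq:weights} give $\lambda_1\lesssim\omega^2$, which bounds the number of ranges. Outside $\cR_{N_0}$, one has $\nu\gtrsim1$, and $|\partial_s\Xi|\gtrsim\lambda_1$ on $\cT$.
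\end{proof}

\subsection{The uniform bound on superradiance}

At points of $\cR_N$ with $W^2<\lambda_1/2$, proposition \ref{prop:pointwise} gives $|Q|\lesssim n_k/(\rho\sqrt{\lambda_1})\lesssim A$. Wherever $W^2<\lambda_1/2$, \eqref{eq:Q} gives $\partial_yQ\gtrsim\sqrt{\lambda_1}\,|\cJ|$. Integrating over $[r_3,r_4]$ shows that
\begin{equation}\label{eq:tunnel}
\sqrt{\lambda_1}\,|\cJ|\lesssim A_H+A_\infty\qquad\text{if $k$ is superradiant and }r_c\lesssim1 .
\end{equation}

\begin{prop}[Core estimate \eqref{I}]\label{prop:amplification}
Every mode satisfies $A_H+A_\infty\lesssim|c|^2$.
\end{prop}
\begin{proof}
\Step{1}{Reduction to bounded frequencies}
Consider the mode with $(\beta_+,\beta_-)=(1,0)$. We claim that $|\alpha_+|\gtrsim1$. This implies the result. Indeed, \eqref{eq:J} then gives $|\alpha_-|\lesssim|\alpha_+|$. By the symmetry $(P_+,P_-)\mapsto(\bar P_-,\bar P_+)$, the amplitudes of any other mode satisfy $\tilde\alpha_+=\alpha_+\tilde\beta_++\bar\alpha_-\tilde\beta_-$. This bounds $\tilde\beta_+$, and \eqref{eq:J} bounds $\tilde\alpha_-$.

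If $k$ is not superradiant, then $|\alpha_+|\ge1$ by \eqref{eq:J}. So let $k$ be superradiant, in which case $|\alpha_-|^2=1+|\alpha_+|^2$, and assume that $|\alpha_+|\le1$. Then $|\cJ|=1$ and $A_H+A_\infty\le4$. If $r_2\ge R_1$, lemma \ref{lem:far} gives
\[
\log\frac{r_2}{4R_0}\lesssim Q(r_2/4)-Q(R_0)\lesssim1 .
\]
Thus $r_2\lesssim1$, and \eqref{eq:tunnel} gives $\Lambda\lesssim1$. Also $\sqrt{\lambda_1}=W(r_2)\le2\omega r_2$. Hence $\omega\sim1$, and $m$ and $\lambda$ are bounded. There is no lower bound on $b$ or $|\omega_+|$.

\Step{2}{Whiting's transform}
Write $P_-=f\exp(i\int K\Delta^{-1}\di r)$. By \eqref{eq:Teukolsky},
\[
\Delta f''+2iKf'-(\lambda+2i\omega r)f=0 .
\]
Since $\beta_-=0$, near $r_+$ the function $f$ is $x^{1-iK_+/b}$ times a smooth function. Its extension by zero is therefore a distributional solution on $\Reals$. At infinity, standard ODE theory gives an expansion, which can be differentiated,
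\[
f=\kappa_-z\big(1+O(z^{-1})\big)+\kappa_+e^{-2i\omega z}z^{-1-4i\omega}\big(1+O(z^{-1})\big),
\]
with full asymptotic series in $z^{-1}$ in the brackets. By \eqref{eq:amplitudes} and $\Delta DDP_-=BP_+$, one has $|\kappa_-|=\sqrt\omega\,|\alpha_-|$ and $|\kappa_+|=B|\alpha_+|/(4\omega^{3/2})$.

The transform $\hat f(\zeta)=\int e^{i\zeta z}f\,\di z$ is holomorphic for $\Im\zeta>0$. With dots for $\zeta$-derivatives, it solves
\begin{multline}\label{eq:Whiting}
\zeta(\zeta-2\omega)\ddot{\hat f}+(4\zeta-6\omega-4i\omega\zeta)\dot{\hat f}\\
+\big(b^2\zeta^2+2K(1)\zeta+2-\lambda-6i\omega\big)\hat f=0 .
\end{multline}
The exponents are $0,4i\omega$ at $\zeta=2\omega$ and $0,-2$ at $\zeta=0$. With $\epsilon=\zeta-2\omega$, it follows that $\hat f=C_0+C_1\epsilon^{4i\omega}+O(\epsilon)$ as $\epsilon\downarrow0$. The only term of $f$ whose transform is discontinuous at $2\omega$ is the leading term that contains $\kappa_+$. So $|C_1|=e^{2\pi\omega}|\Gamma(-4i\omega)\kappa_+|\lesssim|\alpha_+|$.

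For $\epsilon>0$, the function $u=\epsilon^{-2i\omega}\hat f$ solves the real equation
\[
\ddot u+\Big(\frac3\zeta+\frac1\epsilon\Big)\dot u+\Big(\frac{4\omega^2}{\epsilon^2}+\frac{b^2\zeta^2+2K(1)\zeta+2-\lambda}{\zeta\epsilon}\Big)u=0 .
\]
Hence $\zeta^3\epsilon\Im(\bar u\dot u)$ is constant. At $\epsilon=0$, it equals $(2\omega)^4(|C_1|^2-|C_0|^2)$. As $\zeta\to+\infty$, the singularity of $f$ at $z=b$ makes $\hat f$ equal to $e^{ib\zeta}$ times a symbol of order $-2$. So the constant equals $b\zeta^4|\hat f|^2+o(1)$ and is nonnegative. Therefore $|C_0|\le|C_1|\lesssim|\alpha_+|$.

\Step{3}{Continuation to the other singular point}
The parameters in \eqref{eq:Whiting} range over a compact set, on which $\omega\sim1$. Continue $\hat f$ from $2\omega$ through the upper half plane to $i\omega$, and then down the imaginary axis. Continuous dependence and the exponents at $0$ give $|\zeta^2\hat f|\lesssim|C_0|+|C_1|$ on the last segment. On this segment, $\zeta^2\hat f\to-\kappa_-$ as $\zeta\to0$. Thus $1\le|\alpha_-|\lesssim|\alpha_+|$.
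\end{proof}

\section{Energy estimates for wave packets}\label{s:packets}

\subsection{Morawetz estimates at the two ends}

Consider the zones and shells
\begin{align*}
\cZ_H&=\{y\le y_1\},&I_H&=\{y_1/2\le y\le y_1\},\\
\cZ_\infty&=\{r\ge R\},&I_\infty&=\{R\le r\le2R\}.
\end{align*}
Let $E_H$ and $E_\infty$ be the energies in the two zones. We take $y_1$ so small and $R$ so large that both zones are disjoint from $\cR_{N_0}$, that $T_H$ is uniformly time-like on $\cZ_H$, and that $\partial_t$ is uniformly time-like on $\cZ_\infty$.

\begin{lemma}[Model problems]\label{lem:ends}
Universal values of $y_1$ and $R$ can be chosen with the following properties.
\begin{enumerate}
\item Regular data supported in one of the zones are the data of a smooth, charge-free solution $\cF_0$ defined on that zone for all time. For bounded times, it vanishes near $r=r_+$ and $r=\infty$. Its energy is at most $CE(0)$, and $\rho\int_\Reals E_I[\cF_0]\,\di t\lesssim E(0)$ for the corresponding shell $I$.
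\item For a regular solution, the two zones contribute at most a constant times $\sup_tE+\int_\Reals(b^2E_{I_H}+E_{I_\infty})\,\di t$ to $\cM$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\cZ_\infty$, interpolate on $R/2\le r\le R$ between $g$ and the flat metric. This gives a stationary, axisymmetric metric on $\Reals^{1+3}$ in which $\partial_t$ is time-like. Let $\cF_0$ be the solution for this metric. It has a positive conserved energy. Apply the energy identity to $f\partial_r$, with $f=r/(r+R)$. For the flat metric, the bulk term is a positive multiple of $f'e_\pm+(2f/r-f')e_0$, which is at least $R(r+R)^{-2}e$. The error is $O(r^{-2}e)$ and is supported in $r\ge R/2$, so it is absorbed when $R$ is large. The boundary terms are bounded by the energy. This proves (1). For (2), apply the same vector field, cut off in $I_\infty$, to the given solution.

For $\cZ_H$, let $\tilde t=bt/(2r_+)$, $\tilde\phi=\phi-at/(2r_+)$ and $\Sigma_+=\Sigma|_{r=r_+}$. Then
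\begin{multline*}
\frac g\Sigma=-\frac{\sinh^2y}{\Sigma^2}\big(\Sigma_+\di\tilde t-ab\sin^2\theta\,\di\tilde\phi\big)^2+\di y^2+\di\theta^2\\
+\frac{\sin^2\theta}{\Sigma^2}\big((r^2+a^2)\di\tilde\phi+a(r+r_+)(\cosh y-1)\di\tilde t\big)^2 .
\end{multline*}
Thus $g/(y^2\Sigma)$ differs from the metric
\[
-\di\tilde t^2+y^{-2}\big(\di y^2+\di\theta^2+4r_+^2\Sigma_+^{-2}\sin^2\theta\,\di\tilde\phi^2\big)
\]
by $O(y)$ in an orthonormal frame. This is uniform in $a$ and remains true after applying $y\partial_y$. Interpolate between the two metrics on $y_1\le y\le2y_1$, and use the second for all larger $y$. The Killing field $\partial_{\tilde t}$ is time-like for the resulting metric, and the Maxwell equation is conformally invariant.

Now use the vector field $-fy\partial_y$, with $f=y_1/(y+y_1)$. For the displayed metric, the bulk term is a positive multiple of
\[
-(y\partial_yf)e_\pm+(2f+y\partial_yf)e_0\ge\frac{yy_1}{(y+y_1)^2}e_\pm+fe_0 .
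\]
The error is $O(ye)$ and is supported in $y\le2y_1$, so it is absorbed when $y_1$ is small. Since $\di\tilde t\sim b\,\di t$, the identity bounds $b\iint_{\cZ_H}(ye_\pm+e_0)\,\di r\,\di t$ by the energy. This proves (1). For (2), cut off in $I_H$, and note that the integrand of $\cM$ in $\cZ_H$ is comparable to $b^2(y^2e_\pm+e_0)$.
\end{proof}

\subsection{The energy in a shell}

Let $\int\di k=\sum_\ell\int\di\omega$. A \emph{packet} is a superposition $\cF=\int\cG_k\,\di k$ of modes whose amplitudes $c$ are square integrable and supported in a compact set of frequencies with $\omega\omega_+\ne0$. Packets are smooth and charge-free. By the Riemann-Lebesgue lemma, they tend to zero locally, with all derivatives, as $|t|\to\infty$. Plancherel's theorem and \eqref{eq:nk} give
\begin{equation}\label{eq:Plancherel}
\int_\Reals n(t,r)\,\di t\lesssim\int n_k(r)\,\di k .
\end{equation}
In particular, corollary \ref{cor:integrated} gives
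\begin{equation}\label{eq:endshell}
\rho\int_\Reals E_I\,\di t\lesssim\int\tilde wA\,\di k\qquad\text{for }I\in\{I_H,I_\infty\}.
\end{equation}

\begin{prop}[Core estimate \eqref{II}]\label{prop:shell}
For every packet and every shell $I$,
\begin{equation}\label{eq:synthesis}
\sup_tE_I(t)\lesssim\int\tilde wA\,\di k\lesssim\int w_\rho|c|^2\,\di k .
\end{equation}
If $\jm|\hat K|\le\varepsilon\rho$ on the support of $c$, then the first inequality holds with an additional factor $\varepsilon^{1/2}$ on the right. Moreover, $A$ can be replaced by $A_\infty+A_H/\lambda_1$ at the superradiant frequencies with $\rho\ge C\rho(r_c)$.
\end{prop}
\begin{proof}
The second inequality follows from \eqref{eq:weights} and \eqref{I}. The last assertion holds because $A$ enters below only through the bounds of proposition \ref{prop:pointwise} near $I$.

\Step{1}{A narrow band of frequencies}
Suppose that $\jm|\hat K|\le\varepsilon\rho$ with $\varepsilon\le1$. If $\cT$ meets $I$, then $1/v\le\sqrt{\lambda_1}\lesssim\jm$. So, on $I$, proposition \ref{prop:pointwise} gives
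\[
n_k\lesssim A\tilde w\,\jm\log^2(2+1/|u|),\qquad u=\jm\hat K/\rho .
\]
By \eqref{eq:shell}, \eqref{eq:nk} and the Cauchy-Schwarz inequality in $\omega$,
\[
E_I\lesssim\bigg(\int\Big(\frac1\rho\sum_\ell\int_In_k\,\di s\Big)^{1/2}\di\omega\bigg)^2
\lesssim\int_{-\varepsilon}^\varepsilon\log^2(2+1/|u|)\,\di u\int\tilde wA\,\di k .
\]
The first integral is $O(\varepsilon^{1/2})$. It remains to prove \eqref{eq:synthesis} when $\jm|\hat K|>\rho$ on the support of $c$.

By subdividing, take $I=[s_0-\epsilon,s_0+\epsilon]$, where $\epsilon$ is fixed so that $T_P$, frozen at $s_0$, gives a Killing field $\xi$ that is uniformly time-like on $\tilde I=[s_0-10\epsilon,s_0+10\epsilon]$. Call $k$ \emph{slow} if $\cT$ meets $\tilde I$ and $\nu(s_0)\le\nu_0$, where $\nu_0$ is a small constant. We split the packet into three pieces and estimate each separately.

\Step{2}{Frequencies that are not slow}
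For those with $|s_c-s_0|\le4\epsilon$, take a cut-off $\chi$ that falls from $1$ to $0$ in $6\epsilon\le|s-s_0|\le8\epsilon$. For the others, let it fall in $\epsilon\le|s-s_0|\le2\epsilon$. Integrate \eqref{eq:identity} from $t=-\infty$. In both cases, \eqref{eq:Plancherel} and corollary \ref{cor:integrated} give
\[
E_I\lesssim E_{\chi\xi}\lesssim\iint|\partial_s\chi|\,n_k\,\di s\,\di k\lesssim\int\tilde wA\,\di k .
\]

\Step{3}{The middle component at slow frequencies}
Here $\gamma\lesssim\nu_0|\omega|$, so $b\le\rho\lesssim\nu_0$ and $|2\omega-am|\lesssim\nu_0\rho|\omega|$. If $\nu_0$ is small, lemmas \ref{lem:parameters} and \ref{lem:shape}(3) show that
\[
m\ne0,\quad|\omega|\le\tfrac34|m|,\quad|\omega|\sim|m|\sim\sqrt{\lambda_1},\quad\tilde w\sim\rho|m|,
\]
and that $W^2<2\lambda_1$ on $\tilde I$. Also $\mathsf L\lesssim1$, because $\jm|\hat K|>\rho$. So \eqref{eq:pointwise} reads $|U|^2\lesssim A\rho/h$ and $|Z|^2\lesssim Ah/\rho$, where $h\gtrsim1/|m|$.

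Let $\chi$ and $\tilde\chi$ be cut-offs supported in $\tilde I$, with $\chi=1$ on $I$ and $\tilde\chi=1$ on the support of $\chi$. Let $u$ be either $\tilde\chi P_-/B$ or $\tilde\chi DP_-/B$. By \eqref{eq:UZ} and \eqref{eq:PZ},
\[
|u|^2/h+h|\partial_su|^2\lesssim A/\rho .
\]
This implies $\|u\|^2_{H^{1/2}}\lesssim A/\rho$. Indeed, in the integral of $|u(s)-u(\tilde s)|^2/|s-\tilde s|^2$, use the bound on $\partial_su$ where $|s-\tilde s|\le\frac12\max(h(s),h(\tilde s))$ and the bound on $u$ elsewhere. Let $\|\cdot\|$ be the norm of $H^{1/2}(\di s;L^2(\Stwo))$. By \eqref{eq:middle1}, \eqref{eq:orth} and Plancherel's theorem,
\[
\int_\Reals\Big(\|\tilde\chi\Upsilon\|^2+\frac{\|\tilde\chi\,\xi\Upsilon\|^2}{\rho^2m^2}\Big)\di t\lesssim\frac{m^2}{\rho}\int A\,\di k,
\]
since $\xi$ multiplies each mode by a number of size $O(\tilde w)$.

The function $\Upsilon$ solves the Fackerell-Ipser equation $(\Box_g+2p^{-3})\Upsilon=0$ \cite{FI,AB}. Let $\mathcal E$ be its energy for the vector field $\chi\xi$ and the energy-momentum tensor of the free wave equation. Then
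\begin{align*}
\Big|\frac{\di\mathcal E}{\di t}\Big|
&\lesssim\Big|\iint\rho\,(\partial_s\chi)\,\partial_s\bar\Upsilon\,\xi\Upsilon\,\di s\,\di\Omega\Big|+\iint\rho\chi|\Upsilon||\xi\Upsilon|\,\di s\,\di\Omega\\
&\lesssim\rho\,\|\tilde\chi\Upsilon\|\,\|\tilde\chi\,\xi\Upsilon\| .
\end{align*}
Integrating from $t=-\infty$ gives
\begin{equation}\label{eq:FI}
\int_I\int_{\Stwo}\big(\Delta|D\Upsilon|^2+\Delta|D^\dagger\Upsilon|^2+m^2|\Upsilon|^2\big)\di\Omega\,\di r\lesssim\mathcal E\lesssim m^2\int\tilde wA\,\di k .
\end{equation}

\Step{4}{The extreme components at slow frequencies}
Now let $u=\psi_+/p$, and let $\|u\|$ be the supremum over $t$ of its norm in $L^2(I\times\Stwo,\Delta^{-1}\di r\,\di\Omega)$. This is finite. Since $|\omega|\le\frac34|m|$ on the spectrum of $u$, Bernstein's inequality gives $\|\partial_tu\|\le\frac34|m|\|u\|$. Therefore
\[
|m|\|u\|\le\|\mathring Lu\|\le\|L_1u\|+\tfrac34|m|\|u\| .
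\]
By \eqref{eq:NP} and \eqref{eq:FI}, $\|u\|^2\lesssim\int\tilde wA\,\di k$. The argument for $\psi_-$ is the same.
\end{proof}

\begin{corollary}[Bound for the potential]\label{cor:potential}
For every packet and every shell $I$,
\begin{equation}\label{eq:potential}
\sup_t\|\cP\cF(t)\|_I^2\lesssim\rho\int w_\rho^{-1}A\,\di k,
\end{equation}
with the same two refinements as in proposition \ref{prop:shell}. For $I\in\{I_H,I_\infty\}$,
\begin{equation}\label{eq:potential2}
\int_\Reals\|\cP\cF(t)\|_I^2\,\di t\lesssim\int w_\rho^{-1}A\,\di k .
\end{equation}
\end{corollary}
\begin{proof}
Split the packet according to which term of $w_\rho$ is larger. If $|\omega_+|\ge\rho\jm$, let $\tilde\cF$ be the packet with amplitudes $ic/\omega_+$. Then $\cF=\di\,\iota_{T_H}\tilde\cF$, so $\|\cP\cF(t)\|_I\lesssim\rho\|\tilde\cF(t)\|_I$. For the other part, use $\|\cP\cF(t)\|_I\lesssim\|\cF(t)\|_I/\jm$, which for $m\ne0$ follows from $im\cF=\di\,\iota_{\partial_\phi}\cF$. Now apply \eqref{eq:shell}, and either proposition \ref{prop:shell} or \eqref{eq:endshell}.
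\end{proof}

\subsection{The total energy}

\begin{prop}[Core estimate \eqref{III}]\label{prop:total}
For every packet,
\[
\sup_tE_H\lesssim\int w_b|c|^2\,\di k,\qquad\sup_tE\lesssim\int w_1|c|^2\,\di k .
\]
\end{prop}
\begin{proof}
By \eqref{eq:amplitudes} and \eqref{eq:Plancherel},
\[
\limsup_{r\to r_+}\int|f_{T_H}|\,\di t\lesssim\int|\omega_+|A_H\,\di k,\qquad
\limsup_{r\to\infty}\int|f_{\partial_t}|\,\di t\lesssim\int|\omega|A_\infty\,\di k .
\]
Integrate the conservation law for $T_H$ from $t=-\infty$, with a cut-off in $I_H$ and an inner boundary that tends to $r_+$. Together with \eqref{I}, \eqref{II} and \eqref{eq:endshell}, this gives the bound for $E_H$. In the same way, $\partial_t$ gives $E_\infty\lesssim\int w_1|c|^2\di k$. If $\chi$ falls from $1$ to $0$ in $I_\infty$, the same argument gives $|E_{\chi T_H}|\lesssim\int w_1|c|^2\di k$.

Since $E\lesssim E_\infty+E_{\chi T_P}$, it remains to consider $\chi(T_P-T_H)$. This is the sum of a bounded field supported in $\cZ_H$ and fields $\chi_j\partial_\phi$ supported in dyadic shells $I_j$, on which $\rho\sim\rho_j$ and $|\chi_j|+|\partial_s\chi_j|\lesssim\rho_j$. For $\cB=\cF(t)$, one has $\iota_{\partial_\phi}\cB=im\cP\cB-\di(\iota_{\partial_\phi}\cP\cB)$. Inserting this in \eqref{eq:current} and integrating by parts, one finds
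\[
|E_{\chi_j\partial_\phi}|\lesssim\rho_j\jm\,\|\cP\cB\|_{I_j}\|\cB\|_{I_j}\lesssim\rho_j^{1/2}\int w_1|c|^2\,\di k,
\]
by \eqref{eq:synthesis} and \eqref{eq:potential}. The sum over $j$ is bounded.
\end{proof}

\section{Fourier-spectral analysis of the Cauchy problem}\label{s:Cauchy}

\subsection{The amplitudes of a regular solution}

The following is a weak consequence of \cite[theorem 1.2]{Millet}, and also of \cite[part II, theorem A]{SRTdC}. Those results use initial surfaces that cross the future horizon. The solutions below vanish near the bifurcation sphere, so they induce smooth data on such surfaces.

\begin{theorem}[\cite{Millet,SRTdC}]\label{thm:known}
Let $|a|<M$, and let $u$ solve the Teukolsky equation of spin $\pm1$ with smooth, compactly supported data on $\Sigma_0$. For each compact interval $J\subset(r_+,\infty)$, both $u$ and $\partial_tu$ are square integrable over $[0,\infty)\times J\times\Stwo$.
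\end{theorem}

\begin{lemma}[Qualitative decay]\label{lem:qualitative}
A regular solution of azimuthal number $m$ is square integrable over $\Reals\times J\times\Stwo$ for each compact $J$. Its energy is bounded, and its energy in $J$ tends to zero as $|t|\to\infty$.
\end{lemma}
\begin{proof}
The constants in this proof need not be uniform. Theorem \ref{thm:known} applies to $\psi_\pm$, and the isometry $(t,\phi)\mapsto(-t,-\phi)$ covers negative times. For fixed $m$, multiplying the Teukolsky equation by a cut-off times $\bar u$ and integrating by parts bounds the spatial derivatives of $u$ by $u$ and $\partial_tu$. By \eqref{eq:NP}, $\di(p\Upsilon)$ is then square integrable as well. On each sphere, the charge is a bounded linear functional of $(\psi_\pm,p\Upsilon)$. It vanishes for our solution but not for the Coulomb solution, so Poincar\'e's inequality bounds $p\Upsilon$.

The energy identity for a time-like field that equals $T_H$ near $r_+$ and $\partial_t$ near infinity now shows that $E$ is bounded. A smoothly localised energy is integrable in $t$ and has a bounded derivative, so it tends to zero.
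\end{proof}

For almost every $\omega$, the transform $(2\pi)^{-1}\int e^{i\omega t}\cF\,\di t$ solves \eqref{eq:NP}. Its expansion in $S_\pm$ defines modes $\cG_k$, and so defines the amplitudes of $\cF$. These are locally square integrable in $k$. In the same way, $1_{\pm t>0}\cF$ solves the Maxwell equation at radii outside the support of the data, and so has amplitudes at both ends.

\begin{lemma}[Amplitudes and energy]\label{lem:radiation}
Let $\cF$ be regular, and let $J$ be $\Reals$, $(0,\infty)$ or $(-\infty,0)$. The amplitudes of $1_J(t)\cF$ satisfy
\[
\int|\omega||\alpha_\pm|^2\di k\lesssim\limsup_{t\to\mp\infty}1_JE_\infty,\qquad
\int|\omega_+||\beta_\pm|^2\di k\lesssim\limsup_{t\to\pm\infty}1_JE_H .
\]
\end{lemma}
\begin{proof}
Let $\varphi(k)$ be smooth, with compact support in $\{\omega\omega_+\ne0\}$. Then $\Psi(t)=\int e^{-i\omega t}\varphi S_+\,\di k$ is a Schwartz function with values in $L^2(\Stwo)$. By Plancherel's theorem and \eqref{eq:amplitudes},
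\[
2\pi\int|\omega|^{1/2}\alpha_+\bar\varphi\,\di k=\lim_{r\to\infty}\int_J\big\langle r^{-1}\psi_+(t,r),\Psi(t+r_*)\big\rangle\,\di t .
\]
The average of the last integral over $L\le r_*\le2L$ is bounded by
\[
\frac CL\int_JE_\infty(t)^{1/2}\|\Psi\|_{L^2(t+L,\,t+2L)}\,\di t .
\]
As $L\to\infty$, only $t\in[-2L,-L]$ contributes, because $E_\infty$ is bounded. Duality gives the bound for $\alpha_+$. The other three are proved in the same way.
\end{proof}

Let $[c,c']=\sgn(\omega)\,\alpha_+\bar\alpha_+'+\sgn(\omega_+)\,\beta_-\bar\beta_-'$.

\begin{lemma}[Pairing and inversion]\label{lem:pairing}
Let $\cF$ be regular and $\cF'$ a packet, with amplitudes $c$ and $c'$. Then
\begin{equation}\label{eq:pairing}
E_{\partial_t}(\cF,\cF')=\pi\int\omega[c,c']\,\di k,\qquad
E_{\partial_\phi}(\cF,\cF')=-\pi\int m[c,c']\,\di k .
\end{equation}
If $\cF(t)$ is supported inside a shell $I$ at some time $t$, then
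\begin{gather}
\Big|\int[c,c']\,\di k\Big|\lesssim\|\cF(t)\|_I\,\|\cP\cF'(t)\|_I,\label{eq:dual}\\
\int w_\rho|c|^2\,\di k\lesssim\rho\|\cF(t)\|_I^2 .\label{eq:analysis}
\end{gather}
Finally, every regular solution is the limit in energy, uniformly in $t$, of the packets obtained by truncating its amplitudes. So \eqref{eq:Plancherel} and proposition \ref{prop:total} hold for regular solutions, and \eqref{eq:pairing} holds with $\cF'=\cF$.
\end{lemma}
\begin{proof}
Let $\hat\cF^-$ be the transform of $1_{t<0}\cF$. By lemma \ref{lem:radiation}, it has $\alpha_-=\beta_+=0$, and the transform of $1_{t>0}\cF$ has $\alpha_+=\beta_-=0$. So $\hat\cF^-$ has the same $c$ as $\cF$.

Let $\cG$ be a mode with amplitudes $c'$, and let $[r_5,r_6]$ contain the support of the data in its interior. Integrating the conservation law over $t<0$ and using lemma \ref{lem:qualitative}, one finds, for almost every $\omega$ and for $\xi\in\{\partial_t,\partial_\phi\}$,
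\[
E_\xi(\cF,\cG)=-2\pi\big[f_\xi(\hat\cF^-,\cG)\big]_{r_5}^{r_6}.
\]
On either side of the support, these fluxes are independent of $r$, and so is the polarised quantity $\cJ(\hat\cF^-,\cG)$. By \eqref{eq:Poynting}, $(r^2+a^2)f_{\partial_t}+af_{\partial_\phi}=K\cJ/2$. Comparing coefficients gives $f_{\partial_t}=\omega\cJ/2$ and $f_{\partial_\phi}=-m\cJ/2$. By \eqref{eq:J}, $[\cJ]_{r_5}^{r_6}=-[c,c']$. Integration in $k$ proves \eqref{eq:pairing}.

Let $\cF''$ be the packet with amplitudes $c'/\omega$. Then $\di\,\iota_{\partial_t}\cF''=-i\cF'$. A shell is simply connected, so on it $\iota_{\partial_t}\cF''$ differs from $-i\cP\cF'(t)$ by an exact form. Exact forms pair to zero with the closed, compactly supported form $\cF(t)$. Thus \eqref{eq:dual} follows from \eqref{eq:current} and \eqref{eq:pairing}, applied to $\cF$ and $\cF''$. Duality, \eqref{eq:potential} and \eqref{I} give \eqref{eq:analysis}.

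Any regular data are a finite sum of data supported in shells, for some $N$. Hence $\int w_1|c|^2\di k<\infty$. By proposition \ref{prop:total}, the truncated packets converge. Their limit is charge-free and has the same $\psi_\pm$ as $\cF$, so it equals $\cF$ by \eqref{eq:NP}.
\end{proof}

\subsection{Data in the throat and at bounded radius}

\begin{prop}[Core estimate \eqref{IV}]\label{prop:analysis}
If regular data are supported in $\cR_N$, then $\int w_1|c|^2\di k\lesssim E_*$.
\end{prop}
\begin{proof}
Split the data into pieces $\cB_j$ supported in shells on which $\rho\sim\rho_j=2^{-j}$. By \eqref{eq:shell}, $\sum_j\|\cB_j\|^2\lesssim E_*$. Let $c_j$ be the amplitudes of the pieces, and put
\[
\delta(k)=\min\big(1,\,b+|\hat K|/\jm\big).
\]
By \eqref{eq:weights}, $w_\rho\gtrsim(\rho+\delta)w_1$. Fix $\delta_0$ so small that $m\ne0$ and $\delta<\delta_0$ imply $m\omega>0$ and $|\omega|\sim|m|\sim w_1$.

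Write $c=c^\flat+c^\sharp$ as follows. If $m=0$ or $\delta\ge\delta_0$, then $c^\flat=c$. Otherwise, $c^\flat=(0,\beta_-)$ at superradiant frequencies and $c^\flat=0$ at the others. Then $m[c^\sharp,c^\sharp]=|m||c^\sharp|^2$. Since $|E_{\partial_\phi}|\lesssim E_*$, the second identity in \eqref{eq:pairing} gives
\[
\int w_1|c^\sharp|^2\di k\lesssim E_*+\int w_1|c^\flat|^2\di k .
\]
By Schur's test, it is enough to prove that, for each dyadic number $\delta$,
\begin{equation}\label{eq:Schur}
\int_{\delta/2<\delta(k)\le\delta}w_1|c_j^\flat|^2\,\di k\lesssim\min\Big(\frac{\rho_j}{\delta},\frac{\delta}{\rho_j}\Big)^{1/2}\|\cB_j\|^2 .
\end{equation}
If $\rho_j\le C\delta$, this follows from \eqref{eq:analysis}.

Let $\rho_j\ge C\delta$, with $C$ so large that $\delta<\delta_0$. Let $\cF'$ be a packet whose amplitudes satisfy $c'=(c')^\flat$ and are supported in the given range of frequencies. If $m\ne0$, its modes are superradiant and have $\alpha_+=0$. They also have $\rho(r_c)\lesssim b+|K_+/\omega|\lesssim\delta$. By \eqref{eq:tunnel} and \eqref{I},
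\[
A_\infty+\frac{A_H}{\lambda_1}=|\cJ|+\frac{A_H}{\lambda_1}\lesssim\frac{|c'|^2}{\sqrt{\lambda_1}}\lesssim\frac{|c'|^2}{\jm}.
\]
If $m=0$, then $A\lesssim|c'|^2/\jm$ by \eqref{I}. In both cases, apply \eqref{eq:potential} with its refinements, taking $\varepsilon\sim\jm^2\delta/\rho_j$. On the shell that supports $\cB_j$, this gives
\[
\|\cP\cF'(0)\|^2\lesssim(\delta/\rho_j)^{1/2}\int w_1^{-1}|c'|^2\,\di k .
\]
Now \eqref{eq:Schur} follows from \eqref{eq:dual}.
\end{proof}

\subsection{General data}

\begin{prop}[The uniform estimate]\label{prop:uniform}
Every regular solution of azimuthal number $m$ satisfies
\[
\sup_tE(t)+\int(|\omega|+|\omega_+|)A\,\di k\lesssim E_* .
\]
\end{prop}
\begin{proof}
Split the data into three pieces, supported in $\cZ_H\setminus I_H$, in $\cZ_\infty\setminus I_\infty$, and in $\cR_N$ for a universal $N$. The last piece is covered by \eqref{I}, \eqref{III} and \eqref{IV}. So suppose that the data are one of the first two pieces, and let $(I,\xi)$ be $(I_H,T_H)$ or $(I_\infty,\partial_t)$ accordingly.

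\Step{1}{Reduction to a source in a shell}
The evolution equation for $\cB=\cF(t)$ is $\mathcal L_\xi\cB=\di\mathcal H\cB$, where $\mathcal H\cB$ is the pull-back of $\iota_\xi\cF$. On $I$, the bundle map $\mathcal H$ and its derivatives are $O(\rho)$. Let $\cB_0=\cF_0(t)$ be given by lemma \ref{lem:ends}(1). Let $\cC$ be a cut-off in $I$ that leaves the data unchanged, and extend $\cC\cB_0$ by zero. Then
\[
\mathcal S:=(\mathcal L_\xi-\di\mathcal H)\cC\cB_0=\di\chi\wedge(\cP\di-1)\mathcal H\cB_0-\di\mathcal H(\di\chi\wedge\cP\cB_0)
\]
is smooth, closed, and supported inside $I$. The operator $\cP\di$ has norm at most one, and $\cP$ gains a derivative on the support of $\di\chi$. Hence
\[
\int_\Reals\|\mathcal S\|_I^2\,\di t\lesssim\rho^2\int_\Reals\|\cB_0\|_I^2\,\di t\lesssim E(0).
\]

\Step{2}{The energy}
Fix $t$. By Duhamel's formula, $\cF(t)=\cC\cF_0(t)-\cF_1(t)$. Here the regular solution $\cF_1$ is the integral, over $t'$ from $0$ to $t$, of the solutions with data $\mathcal S(t')$ at time $t'$. Let $c_1$ be its amplitudes. By \eqref{eq:dual} and \eqref{eq:potential2}, every packet $\cF'$ satisfies
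\[
\Big|\int[c_1,c']\,\di k\Big|\lesssim\int_\Reals\|\mathcal S\|_I\|\cP\cF'\|_I\,\di t'\lesssim E(0)^{1/2}\Big(\int w_\rho^{-1}|c'|^2\di k\Big)^{1/2}.
\]
Thus $\int w_\rho|c_1|^2\di k\lesssim E(0)$, and proposition \ref{prop:total} applies to $\cF_1$. For data in $\cZ_\infty$, it gives $\sup_tE\lesssim E(0)\le E_*$. For data in $\cZ_H$, since $w_1\le w_b/b$, it gives
\[
\sup_tE+b^{-1}\sup_tE_H\lesssim b^{-1}E(0)\sim E_* .
\]

\Step{3}{The amplitudes}
By the definition of $A$,
\[
(|\omega|+|\omega_+|)A\lesssim|\omega|A_\infty+\min\big(|\omega|+|\omega_+|,\,|\omega_+|/b\big)A_H .
\]
For data in $\cZ_H$, lemma \ref{lem:radiation} and step 2 complete the proof. For data in $\cZ_\infty$, they do so except at the frequencies with $|\omega_+|\le|\omega|/2$ when $b\le1/2$. At these frequencies, $m\ne0$ and $|\omega|\sim w_1$. Since $\partial_t$ is bounded on the support of the data, \eqref{eq:pairing} and \eqref{III} give, by duality, $\int\omega^2w_1^{-1}|c|^2\di k\lesssim E(0)$. With \eqref{I}, this covers the remaining frequencies.
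\end{proof}

\section{The energy bound, the Morawetz estimate, and sharpness}\label{s:proofs}

\subsection{The upper bounds}

By orthogonality in $m$, proposition \ref{prop:uniform} gives
\begin{equation}\label{eq:uniform}
\sup_tE(t)\lesssim E_*
\end{equation}
for all regular solutions when $0<a<1$. The constraint on the data does not involve the metric. For fixed regular data, the solution depends continuously on $a$ over bounded times. So \eqref{eq:uniform} also holds for $a=0$ and $a=1$.

\begin{proof}[Proof of \eqref{eq:main}]
By \eqref{eq:Coulomb} and lemma \ref{lem:density}, we may take the data to be regular. Let $T=1+|t|$. If $bT\gtrsim1$, the weight in \eqref{eq:main} is comparable to $r/\rho$, and \eqref{eq:uniform} applies.

Otherwise, split the data using a cut-off in a shell on which $x\ge b$, $\rho\sim1/T$ and $\rho\le1/(2T)$. For the outer piece, $E_*$ is bounded by a constant times the integral in \eqref{eq:main}, so \eqref{eq:uniform} applies again. Along causal curves, $|\di r/\di t|\le\Delta\le\rho^2$. The inner piece therefore stays in $\{\rho\le1/T\}$ up to time $t$. By \eqref{eq:Gronwall}, its energy changes by at most a bounded factor.
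\end{proof}

Since $r/\rho\le r_+/(2b)\le1/b$, the upper bound in \eqref{eq:sharp} follows.

\begin{proof}[Proof of theorem \ref{thm:Morawetz}]
By \eqref{eq:Coulomb}, we may assume that $F$ is charge-free. For $0<\varepsilon\le1$ and $j\in\{0,1\}$, consider the time averages
\[
\mathcal A_jF=\int_0^1(1-u)^jF(\,\cdot+\varepsilon u)\,\di u .
\]
We claim that $\cM[\mathcal A_jF]\lesssim\log(2/\varepsilon)E_*[F]$. By lemma \ref{lem:density}, continuity in $a$, Fatou's lemma and orthogonality, it is enough to prove this for regular solutions of azimuthal number $m$ with $0<a<1$.

The average multiplies each mode by a factor of size $O(\min(1,|\varepsilon\omega|^{-1}))$. By \eqref{eq:Plancherel}, corollary \ref{cor:integrated}, the bound $\nu\gtrsim\rho$, and proposition \ref{prop:uniform}, a shell $I$ contributes at most a constant times
\[
\rho^2\int_\Reals E_I[\mathcal A_jF]\,\di t\lesssim\rho^{1/4}\log(2/\varepsilon)\int\tilde wA\,\di k\lesssim\rho^{1/4}\log(2/\varepsilon)E_*[F].
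\]
Sum this over the dyadic shells from $I_H$ to $I_\infty$. Lemma \ref{lem:ends}(2) and \eqref{eq:uniform} bound the contributions of the two zones, which proves the claim.

Since $F=\mathcal A_0F-\varepsilon\mathcal A_1\mathcal L_{\partial_t}F$, it follows that
\[
\cM[F]\lesssim\log(2/\varepsilon)\big(E_*[F]+\varepsilon^2E_*[\mathcal L_{\partial_t}F]\big).
\]
Take $\varepsilon^2=\min(1,E_*[F]/E_*[\mathcal L_{\partial_t}F])$.
\end{proof}

\subsection{The lower bound}

The next lemma is the analogue for Maxwell fields of Sbierski's description of the energy of a Gaussian beam \cite{Sbierski}.

\begin{lemma}[Gaussian beams]\label{lem:beams}
Let $\mathbf x$ be a future-directed null geodesic from $\Sigma_0$ to $\Sigma_{t_1}$, with $-g(\partial_t,\dot{\mathbf x})=1$. There is a sequence of regular solutions such that, for each smooth vector field $\xi$ and $t\in[0,t_1]$, the energy $E_\xi(t)$ converges to the value of $-g(\xi,\dot{\mathbf x})$ on $\Sigma_t$.
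\end{lemma}
\begin{proof}
The constants here may depend on the geodesic. Let $d$ be the distance to it. By \cite{Ralston,Sbierski}, there is a complex function $\varphi$ near the geodesic with $\Im\varphi\sim d^2$, $g(\nabla\varphi,\nabla\varphi)=O(d^3)$, and $\nabla\varphi=\dot{\mathbf x}$ on the geodesic.

Along the geodesic, solve $2\nabla_{\dot{\mathbf x}}\fa+(\Box_g\varphi)\fa=0$ for a one-form $\fa$ that annihilates $\dot{\mathbf x}$, and for which $\di\varphi\wedge\fa$ is nonzero and has the same duality as $\cF$. These conditions propagate, since $\fa$ is a multiple of a parallel form. Extend $\fa$, with support near the geodesic, so that $\fa(\nabla\varphi)=0$. Choose $\fa_1$, with the same support, so that $i\fa_1(\nabla\varphi)=-\operatorname{div}\fa$. Both conditions are met by adding multiples of $\di t$. Put
\[
\cG=\hbar^{1/4}\,\di\big((\fa+\hbar\fa_1)e^{i\varphi/\hbar}\big).
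\]
Then $\di\cG=0$ and $\di{*\cG}=\hbar^{1/4}e^{i\varphi/\hbar}O(\hbar^{-2}d^3+\hbar^{-1}d+1)$.

The norm of $d^je^{i\varphi/\hbar}$ in $L^2(\Sigma_t)$ is of order $\hbar^{3/4+j/2}$. So $\cG$ has norm of order one, while $\di{*\cG}$ and the part of $\cG$ with the opposite duality are $O(\hbar^{1/2})$. By the energy inequality, the solution whose data are the pull-back of $\cG$ differs from $\cG$ by $O(\hbar^{1/2})$ for $t\in[0,t_1]$. As $\hbar\to0$, its energy-momentum tensor concentrates on the geodesic and becomes proportional to $\dot{\mathbf x}\otimes\dot{\mathbf x}$. It remains to normalise the conserved quantity $E_{\partial_t}$ to be $1$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:sharp}]
By time reversal, let $t>0$. The Coulomb solutions show that the supremum is at least $1$. So we may assume that $G$ is large, and in particular that $a\ge0.9$.

Consider the outgoing equatorial null geodesic with energy $1$ and angular momentum $2/a$. For it, $K=\Delta+2z\ge2\sqrt\Delta$, and
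\[
r^4\dot r^2=K^2-\Delta(2/a-a)^2,\qquad r^2\dot t=(r^2+a^2)K/\Delta+2-a^2 .
\]
Since $2/a-a\le3/2$, there is no turning point, and $\di r/\di t\sim\Delta\ge x^2$ for $r\le3$. If the geodesic starts on $\Sigma_0$ at $x=x_0\le1$, it reaches $r=3$ by the time $C_1/x_0$. Take $x_0=\max(b,C_1/t)\sim1/G$. Then
\[
-g(T_P,\dot{\mathbf x})=\frac{\Delta+2z}{r^2+a^2}
\]
is comparable to $x_0$ at time $0$ and to $1$ at time $t$. Since $E\sim E_{T_P}$, lemma \ref{lem:beams} gives solutions with $E(t)\gtrsim G\,E(0)$.
\end{proof}

This completes the proof of theorem \ref{thm:energy}. Starting the geodesic at an arbitrary $x_0\in[b,1]$ shows that the weight in $E_*$ has the optimal size at each such radius.

\begin{proof}[Proof of corollary \ref{cor:asymptotics}]
For a regular solution, a smoothly localised energy is integrable in time by theorem \ref{thm:Morawetz}, and it has a bounded derivative by theorem \ref{thm:energy}. It therefore tends to zero. The first assertion follows from \eqref{eq:main}, \eqref{eq:Coulomb} and lemma \ref{lem:density}.

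Let $a=1$. Dominated convergence in \eqref{eq:main} gives $E(t)=o(|t|)$. For large $t$, choose $x_0$ in the preceding proof so that the geodesic reaches $r=3$ exactly at time $t$. Then $x_0\le C_1/t$. So the map from finite energy data to the field on $\Sigma_t\cap\{2\le r\le4\}$ has squared norm at least $t/C$. The uniform boundedness principle gives the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} L. Andersson, T. B\"ackdahl and P. Blue, Decay of solutions to the Maxwell equation on the Schwarzschild background, \emph{Class. Quantum Grav.} 33 (2016), 085010.

\bibitem{AB} L. Andersson and P. Blue, Uniform energy bound and asymptotics for the Maxwell field on a slowly rotating Kerr black hole exterior, \emph{J. Hyperbolic Differ. Equ.} 12 (2015), 689--743. arXiv:1310.2664.

\bibitem{AMPW} L. Andersson, S. Ma, C. Paganini and B. F. Whiting, Mode stability on the real axis, \emph{J. Math. Phys.} 58 (2017), 072501.

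\bibitem{Aretakis} S. Aretakis, Decay of axisymmetric solutions of the wave equation on extreme Kerr backgrounds, \emph{J. Funct. Anal.} 263 (2012), 2770--2831.

\bibitem{BH} J. Bardeen and G. T. Horowitz, Extreme Kerr throat geometry: a vacuum analog of $\mathrm{AdS}_2\times S^2$, \emph{Phys. Rev. D} 60 (1999), 104030.

\bibitem{BTdC} G. Benomio and R. Teixeira da Costa, The Maxwell equations on full sub-extremal and extremal Kerr spacetimes, arXiv:2512.08917.

\bibitem{Blue} P. Blue, Decay of the Maxwell field on the Schwarzschild manifold, \emph{J. Hyperbolic Differ. Equ.} 5 (2008), 807--856.

\bibitem{CTdC} M. Casals and R. Teixeira da Costa, The Teukolsky-Starobinsky constants: facts and fictions, \emph{Class. Quantum Grav.} 38 (2021), 165016.

\bibitem{Chandra} S. Chandrasekhar, \emph{The mathematical theory of black holes}, Oxford University Press, 1983.

\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, Decay for solutions of the wave equation on Kerr exterior spacetimes III: the full subextremal case $|a|<M$, \emph{Ann. of Math.} 183 (2016), 787--913.

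\bibitem{Dolan} S. R. Dolan, Electromagnetic fields on Kerr spacetime, Hertz potentials and Lorenz gauge, arXiv:1906.04808.

\bibitem{FI} E. D. Fackerell and J. R. Ipser, Weak electromagnetic fields around a rotating black hole, \emph{Phys. Rev. D} 5 (1972), 2455--2458.

\bibitem{FGW} A. J. Fang, E. Giorgi and J. Wan, Wave decay and horizon instability on strongly charged extremal Kerr-Newman black holes, arXiv:2606.29956.

\bibitem{Fefferman} C. Fefferman, The uncertainty principle, \emph{Bull. Amer. Math. Soc.} 9 (1983), 129--206.

\bibitem{Gajic} D. Gajic, Azimuthal instabilities on extremal Kerr, arXiv:2302.06636.

\bibitem{HK} L. He and S. Klainerman, A physical space derivation of Morawetz-energy estimates in Kerr spacetimes for the full subextremal case, arXiv:2612.36763.

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966), 258--279.

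\bibitem{Lunin} O. Lunin, Maxwell's equations in the Myers-Perry geometry, \emph{J. High Energy Phys.} 12 (2017), 138.

\bibitem{Ma} S. Ma, Uniform energy bound and Morawetz estimate for extreme components of spin fields in the exterior of a slowly rotating Kerr black hole I: Maxwell field, \emph{Ann. Henri Poincar\'e} 21 (2020), 815--863.

\bibitem{Millet} P. Millet, Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$, arXiv:2302.06946.

\bibitem{Pasqualotto} F. Pasqualotto, The spin $\pm1$ Teukolsky equations and the Maxwell system on Schwarzschild, \emph{Ann. Henri Poincar\'e} 20 (2019), 1263--1323.

\bibitem{Ralston} J. Ralston, Gaussian beams and the propagation of singularities, in \emph{Studies in partial differential equations}, MAA Stud. Math. 23 (1982), 206--248.

\bibitem{Sbierski} J. Sbierski, Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes, \emph{Anal. PDE} 8 (2015), 1379--1420.

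\bibitem{SR} Y. Shlapentokh-Rothman, Quantitative mode stability for the wave equation on the Kerr spacetime, \emph{Ann. Henri Poincar\'e} 16 (2015), 289--345.

\bibitem{SRTdC} Y. Shlapentokh-Rothman and R. Teixeira da Costa, Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range $|a|<M$. Part I: frequency space analysis, arXiv:2007.07211. Part II: physical space analysis, arXiv:2302.08916.

\bibitem{ST} J. Sterbenz and D. Tataru, Local energy decay for Maxwell fields part I: spherically symmetric black-hole backgrounds, \emph{Int. Math. Res. Not.} (2015), 3298--3342.

\bibitem{TdC} R. Teixeira da Costa, Mode stability for the Teukolsky equation on extremal and subextremal Kerr spacetimes, \emph{Comm. Math. Phys.} 378 (2020), 705--781.

\bibitem{Teukolsky} S. A. Teukolsky, Perturbations of a rotating black hole. I, \emph{Astrophys. J.} 185 (1973), 635--647.

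\bibitem{Whiting} B. F. Whiting, Mode stability of the Kerr black hole, \emph{J. Math. Phys.} 30 (1989), 1301--1305.

\end{thebibliography}

\end{document}
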